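\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Tmat}{\mathcal{T}_{\mathrm{mat}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\Est}{\textsc{Est}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

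\title{Semidefinite Programming in the Time of One Newton Step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that solves a dense semidefinite program (SDP) with $n\times n$ matrices and $m=n^a$ constraints, $1\le a\le2$, to relative accuracy $\delta$ in expected time
\[
m\,n^{2+a^2/8+o(1)}\log(1/\delta).
\]
Up to the logarithm, this is the best known bound for multiplying an $m\times n^2$ matrix by its transpose, that is, for forming the Hessian of a single Newton step. For $m=n$ the exponent drops from $3.5$ to $3.125$. With a second bound for $m\le n$, we improve on all previous high-accuracy solvers whenever $3/5<a<2$.

The algorithm follows the central path without computing Newton steps. It recenters by a stochastic first-order method on the logarithm of the iterate, and a typical step reads only a small sample of the input.
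\end{abstract}

\section{Introduction}

Semidefinite programming is a basic tool of approximation algorithms, control theory and polynomial optimization. We study the cost of solving a general dense instance with logarithmic dependence on the accuracy.

\begin{definition}[Semidefinite programming]\label{def:sdp}
The input consists of symmetric $n\times n$ matrices $C,A_1,\dots,A_m$, with the $A_i$ linearly independent, and a vector $b\in\R^m$. The primal and dual problems are
\[
\max\{\ip CX: X\succeq0,\ \ip{A_i}X=b_i\ \forall i\},\qquad
\min\Big\{b^\top y: S=\sum_i y_iA_i-C\succeq0\Big\}.
\]
\end{definition}

\paragraph{Cutting plane and interior point methods.}
Let $\omega$ be the exponent of matrix multiplication, now known to be at most $9/4$ \cite{Ope26}. Cutting plane methods \cite{LSW15,JLSW20} take time\footnote{$O^*$ hides $n^{o(1)}$ factors and $\wt O$ hides powers of $\log n$. In the introduction we also suppress logarithms of the accuracy.} $O^*(m(mn^2+m^2+n^\omega))$. The interior point method of Jiang, Kathuria, Lee, Padmanabhan and Song \cite{JKLPS20} takes $O^*(\sqrt n(mn^2+m^\omega+n^\omega))$. Huang, Jiang, Song, Tao and Zhang \cite{HJSTZ22} improved this when $m$ is close to $n^2$. Recently, Song and Zhang \cite{SZ26} improved it when $m<n$, using a matrix Lee--Sidford barrier.

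All of these bounds pay for reading the input, of size $mn^2$, at least $\sqrt{\min\{m,n\}}$ times. In particular, none is below $mn^{2.5}$ for any $m\ge n$. Reading the input in every iteration is singled out in \cite{JKLPS20} as the obstacle to further progress. This leads to the question we address:
\begin{center}
\emph{Does solving an SDP have to cost more than one Newton step?}
\end{center}

\subsection{Our results}

The formal version of the following result is Theorem~\ref{thm:main}.

\begin{theorem}[Main result, informal]\label{thm:informal}
A randomized algorithm solves an SDP with $n\times n$ matrices and $m=n^a$ constraints in expected time
\[
O^*\big(mn^{2+a^2/8}\big)\quad\text{if }1\le a\le2,\qquad\quad
O^*\big(\min\{m^{2/3}n^{5/2},\,n^{25/8}\}\big)\quad\text{if }3/5\le a\le1.
\]
\end{theorem}

The Hessian of the log barrier is the Gram matrix of $m$ vectors of length $n^2$, and the best known bound for computing such a matrix is $O^*(mn^{2+a^2/8})$ \cite{Uzn26}. So for every $m\ge n$, the whole SDP is solved within the time bound for one exact Hessian. Previously this was known only at the endpoint $a=2$.

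Table~\ref{tab:compare} compares the bounds, all evaluated with the current matrix multiplication exponents. For $1\le a<2$ we have $2+a+a^2/8<5/2+a$. For $3/5<a\le1$ we have $5/2+2a/3<2+3a/2$. The improvement is therefore polynomial throughout $3/5<a<2$.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|c|c|c|c|c|c|}
\hline
{\bf Reference}&{\bf Runtime}&$a=\frac34$&$1$&$\frac54$&$\frac32$&$\frac74$&$2$\\ \hline
\cite{LSW15,JLSW20}&$m(mn^2+m^2+n^\omega)$&3.5&4&4.5&5&5.5&6\\ \hline
\cite{JKLPS20}&$\sqrt n(mn^2+m^\omega+n^\omega)$&3.25&3.5&3.75&4&4.438&5\\ \hline
\cite{HJSTZ22}&$\sqrt n(m^2+n^4)+m^\omega+n^{2\omega}$&4.5&4.5&4.5&4.5&4.5&4.5\\ \hline
\cite{SZ26}&$n^\omega+m^{3/2}n^2$, for $m\le n$&3.125&3.5&--&--&--&--\\ \hline
This paper&Theorem~\ref{thm:informal}&\bf3&\bf3.125&\bf3.446&\bf3.782&\bf4.133&4.5\\ \hline
Open target&$mn^2+m^\omega+n^\omega$&2.75&3&3.25&3.5&3.938&4.5\\ \hline
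\end{tabular}
\caption{The exponent of $n$ in the runtime when $m=n^a$.}\label{tab:compare}
\end{table}

The last row is the bound asked for in \cite{HJSTZ22}. We neither prove nor refute it. For $m\ge n$ we exceed it by a factor $n^{1/8}$ at $m=n$, and by at most $n^{0.32}$ in general. We also gain nothing for $m\le n^{3/5}$, and unlike \cite{JKLPS20} we use randomness.

\subsection{Technique overview}

\subsubsection{The central path in the log domain}

Write $\cA(X)=(\ip{A_i}X)_{i}$, and let $P$ be the orthogonal projection onto the span of the $A_i$. After normalization, a central point is a feasible pair with $X^*S^*=I$. Following Permenter \cite{Per20}, we keep $XS=I$ at all times and allow the linear constraints to be violated. So $X=e^V$ and $S=e^{-V}$, and the violation is measured by
\[
\rho=P(X-X^*)-(I-P)(S-S^*),
\]
which can be computed without knowing $X^*$. Distance to the target is measured by the divergence $D=\ip X{S^*}+\ip{X^*}S-2n$. We cut the central path into about $\sqrt{n/g}$ phases of divergence $g$ each, where $g=n^2/m$ when $m\ge n$.

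\subsubsection{Our techniques}

\paragraph{First-order recentering.}
Along the flow $\dot V=-\rho$, the Bregman divergence of $\tr(e^V+e^{-V})$ to the target decreases at rate $\|\rho\|_F^2+D$. In a suitable basis it starts at $\wt O(g)$. Polylogarithmic time therefore suffices to shrink $D$, and we discretize this time into $\wt O(g)$ steps. The point is that each step can read only about a $1/g$ fraction of the input.

\paragraph{Sampling at several time scales.}
Computing $\rho$ requires one product with $\cA$ and one with $\cA^*$. For $\cA^*$ we sample Pauli coefficients of $\rho$. The resulting noise is isotropic and proportional to $\rho$, so the term $\|\rho\|_F^2$ absorbs it.

The product $\cA(X+S)$ is harder, because $X$ and $S$ may have eigenvalues of order $g$. We keep one anchor point for each dyadic time scale $\tau$ and pull $V$ toward it. The pull limits the typical movement of $X+S$ over $\tau$ steps to about $\sqrt{\tau g}$ in Frobenius norm. As a result, $\wt O(m\tau)$ samples suffice for the difference between consecutive anchors.

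\paragraph{Balancing the constraints.}
A sampling error that persists for $\tau$ steps must also be small in operator norm. This can fail when a few directions in $\R^n$ carry much of the leverage of the $A_i$. We find $\wt O(\tau)$ directions whose exact treatment removes the problem, by repeatedly damping heavy directions while lowering a ridge parameter.

\paragraph{Low-rank updates.}
Between phases, the basis and the Hessian are updated at low rank, as in \cite{JKLPS20,HJSTZ22}. Within a phase, most matrix exponentials are replaced by low-rank corrections to the latest anchor.

\subsubsection{Bottlenecks of our method}

Three costs separate us from the last row of Table~\ref{tab:compare}. First, sampling is useful only after the $A_i$ have been rescaled explicitly, which costs $n^{25/8}$ at $m=n$. Second, we maintain an exact Hessian. Third, a phase uses about $mg$ samples from among $n^2$ coefficients. This forces $g\le n^2/m$, and hence $\sqrt{m/n}$ passes over the input. These are limitations of the method and are not lower bounds for SDP.

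\subsection{Related work}

\paragraph{Interior point methods.}
The divergence $D$, its value along the central path, and the recovery of feasible points from an exactly complementary pair appear in \cite{Per20}, where recentering uses Newton's method. Sampled steps were used for linear programming in \cite{CLS19,BLSS20}. Our dyadic update schedule is in the style of \cite{LV21}.

\paragraph{First-order methods.}
Matrix multiplicative weights and its sampled variants \cite{AK07,BDGV26} solve SDPs with polynomial dependence on the accuracy. The hyperbolic cosine potential is studied in \cite{GHS20}. Randomly refreshed anchors, and averaging toward them, come from \cite{AM22}. Nested anchors appear in \cite{ZXG18}, and sampling from differences in \cite{CJST19}.

\paragraph{Sampling.}
We use the Pauli basis as in \cite{Gro11}, the argument of Ahlswede and Winter \cite{AW02}, and leverage score estimation as in \cite{SS11}. Our balancing lemma is a two-sided matrix relative of the row reweighting in \cite{CLM15}, with a decreasing ridge as in \cite{KLM14}.

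\section{Preliminaries}

\subsection{Notation}

We write $\Sn$ for the real symmetric $n\times n$ matrices, and $\|\cdot\|_\op$, $\|\cdot\|_F$, $\|\cdot\|_1$ for the operator, Frobenius and nuclear norms. Put $\cA^*y=\sum_iy_iA_i$, $H=\cA\cA^*$, $P=\cA^*H^{-1}\cA$ and $P^\perp=I-P$. We assume that $n\ge2$ is a power of two; Section~\ref{sec:init} arranges this.

Let $\Lambda=\lceil c_0\log n\rceil$ for a sufficiently large absolute constant $c_0$. The constants in $\lesssim$, $O(\cdot)$ and $\Omega(\cdot)$ are absolute and do not depend on $c_0$. \emph{With high probability} (w.h.p.) means with failure probability $\mathrm{poly}(n)e^{-\Omega(\Lambda)}$.

We count operations on real numbers, including elementary functions and random draws. As in \cite{JKLPS20}, the spectral decomposition of a symmetric $k\times k$ matrix is a primitive of cost $k^{\omega+o(1)}$.

\subsection{Useful facts}

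\begin{fact}[Trace functions; see \cite{Bha97}]\label{fact:trace}
If $f$ is convex and $C^1$, then $\tr f(V)$ is convex on $\Sn$ with gradient $f'(V)$. If $f$ is $\kappa$-Lipschitz, then $\|f(V)-f(V')\|_F\le\kappa\|V-V'\|_F$. The Golden--Thompson inequality states that $\tr e^{V+E}\le\ip{e^V}{e^E}$. Moreover, $e^E\preceq I+E+E^2$ when $\|E\|_\op\le1$.
\end{fact}

\begin{fact}[Matrix Bernstein \cite{Tro12}]\label{fact:bern}
Let $N_i$ be independent, centered, symmetric $k\times k$ matrices with $\|N_i\|_\op\le r$ and $\|\sum_i\E N_i^2\|_\op\le v$. Then $\Pr[\|\sum_iN_i\|_\op\ge s]\le2k\exp(-s^2/(2v+2rs/3))$.
\end{fact}

\begin{fact}[{Range finder \cite[Corollary 10.9]{HMT11}}]\label{fact:hmt}
Let $M\in\Sn$ have singular values $\sigma_1\ge\sigma_2\ge\cdots$, and let $k\ge4$. Let $\Pi$ project onto the range of $M\Omega$, where $\Omega$ is an $n\times2k$ standard Gaussian matrix. With probability $1-O(e^{-k})$,
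\[
\|(I-\Pi)M\|_\op\lesssim\sigma_{k+1}+k^{-1/2}\Big(\sum_{j>k}\sigma_j^2\Big)^{1/2}.
\]
\end{fact}

\paragraph{The Pauli basis.}
Index rows and columns by $\mathbb F_2^{\log_2n}$. For each pair $\alpha=(u,v)$ with $u\cdot v=0$, let $Q_\alpha$ have entry $(-1)^{v\cdot x}/\sqrt n$ at position $(x,x+u)$ for every $x$, and zeros elsewhere. These matrices form an orthonormal basis of $\Sn$, and $Q_\alpha^2=I/n$. Walsh--Hadamard transforms convert between $M$ and its coefficients $M_\alpha=\ip{Q_\alpha}M$ in time $\wt O(n^2)$.

\paragraph{The divergence.}
For $X,X'\succ0$, let $D(X,X')=\tr(X^{-1}X')+\tr(X'^{-1}X)-2n$. Let $\rk_\kappa(X,X')$ be the number of eigenvalues of $X^{-1}X'$ outside $[e^{-\kappa},e^\kappa]$. Both quantities are symmetric and invariant under congruence.

\begin{lemma}\label{lem:div}
Let $X,X',X''\succ0$, and put $D_1=D(X,X')$ and $D_2=D(X',X'')$. Then:
\begin{enumerate}
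\item $\sqrt{D(X,X'')}\le\sqrt{D_1}+\sqrt{D_2}+2\sqrt{D_1D_2}$.
\item $\rk_\kappa(X,X')\le D_1/\kappa^2$, and $\rk_{\kappa+\kappa'}(X,X'')\le\rk_\kappa(X,X')+\rk_{\kappa'}(X',X'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_1=X^{-1/2}X'^{1/2}$ and $M_2=X'^{-1/2}X''^{1/2}$. Then $D_i=\|M_i-M_i^{-\top}\|_F^2$, so $\|M_i^{\pm1}\|_\op\le1+\sqrt{D_i}$. Part 1 follows from
\[
M_1M_2-(M_1M_2)^{-\top}=M_1(M_2-M_2^{-\top})+(M_1-M_1^{-\top})M_2^{-\top}.
\]
The first claim of Part 2 follows from $x+1/x-2\ge\log^2x$. For the second, the number of eigenvalues of $X^{-1}X'$ above $e^\kappa$ is the least codimension of a subspace on which $X'\preceq e^\kappa X$. Intersect two such subspaces, and argue in the same way for the small eigenvalues.
\end{proof}

\paragraph{The central path.}
Suppose that both problems are strictly feasible. For each $t\in\R$ there is then a unique $X(t)\succ0$ such that, with $S(t)=X(t)^{-1}$,
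\begin{equation}\label{eq:path}
\cA(X(t))=e^tb,\qquad S(t)+e^tC\in\operatorname{range}\cA^*.
\end{equation}
The matrices $e^{-t}X(t)-e^{-s}X(s)$ and $e^{-t}S(t)-e^{-s}S(s)$ are orthogonal. Expanding their inner product gives
\begin{equation}\label{eq:cosh}
D(X(t),X(s))=2n(\cosh(t-s)-1).
\end{equation}

\paragraph{Frames.}
A \emph{frame} is an invertible matrix $W$, stored with the scaled data $W^\top A_iW$ and $W^\top CW$, the Gram matrix $H$ of the scaled constraints, and $H^{-1}$. In this frame a point $X$ is represented by $W^{-1}XW^{-\top}$. Equation \eqref{eq:path} holds in every frame. Sections~\ref{sec:recenter} and~\ref{sec:sampling} work in one fixed frame and omit $W$ from the notation.

\section{Matrix Multiplication}

Let $\Tmat(p,q,r)$ be the cost of multiplying a $p\times q$ matrix by a $q\times r$ matrix, and let $\omega(x,y,z)$ be the exponent of $\Tmat(n^x,n^y,n^z)$. This exponent is symmetric, homogeneous and convex \cite{LR83}.

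\begin{lemma}[{\cite[Theorem 1.1 and Corollary 1.2]{Uzn26}}]\label{lem:mm}
For $x\ge y\ge z\ge0$,
\[
\omega(x,y,z)\le x+y+\frac{\max\{0,\,z(x+y)-xy\}^2}{4xyz},
\]
where the fraction is $0$ if $z=0$. In particular, $\omega(1,k,1)=2$ for $k\le\frac12$, and $\omega(1,k,1)\le1+k+\frac1{4k}$ for $k\ge\frac12$.
\end{lemma}

The cost of a rank-$r$ frame update and the cost of a phase will be, respectively,
\begin{align*}
\cU(r)&=\Tmat(mn,n,r)+\Tmat(m,nr,m)+n^\omega,\\
\cP(g,\tau)&=\cU(g)+\Tmat(m,n^2,g)+\Tmat(n,ng,n)
+g\Big(m(m+n)\tau+\frac{n^\omega}\tau+\Tmat(n,n,\sqrt{g\tau})\Big).
\end{align*}
Rounding $g$ and $\tau$ to integers affects only constant factors.

\begin{lemma}\label{lem:large}
Let $m=n^a$ with $1\le a\le2$. Put $\gamma=2-a$, $g=n^\gamma$ and $\tau=n^{\gamma^2/8}$. Then $\sqrt{n/g}\,\cP(g,\tau)+\cU(n)=O^*(mn^{2+a^2/8})$.
\end{lemma}

\begin{proof}
The two products in $\cU(n)$ have exponents at most $2+a+\frac1{4(1+a)}$ and $2+a+a^2/8$, as required. Since $(1-\gamma)/2+\gamma^2/8=a^2/8$, it remains to bound the exponent of each term of $\cP$ by $2+a+\gamma^2/8$.
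\begin{itemize}
\item For $\Tmat(mn,n,g)$, take $(x,y,z)=(3-\gamma,1,\gamma)$. Then $z(x+y)-xy=\gamma^2-(1-\gamma)(3-2\gamma)\le\gamma^2$ and $4xyz\ge8\gamma$.
\item For $\Tmat(m,n^2,g)$, take $(x,y,z)=(2,a,\gamma)$. Then $z(x+y)-xy\le\gamma(2+a)-2a\gamma=\gamma^2$ and $4xyz\ge8\gamma$.
\item The term $\Tmat(m,ng,m)$ dominates $\Tmat(n,ng,n)$. Its exponent is at most
\[
a+1+\gamma+\frac{a^2}{4(1+\gamma)}=2+a+\frac{\gamma^2}8-\frac{\gamma(1-\gamma)(8-\gamma)}{8(1+\gamma)}.
\]
\item We have $gm^2\tau=mn^{2+\gamma^2/8}$. Also $m^2\tau^2=n^{4-2\gamma+\gamma^2/4}\ge n^{9/4}$, so $n^\omega/\tau\le m^2\tau$. Finally, $\sqrt{g\tau}\le n^{9/16}$ and $\omega(1,\frac9{16},1)<\frac{17}8$, while $m^2\tau\ge n^{17/8}$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:small}
Let $m=n^a$ with $3/5\le a\le1$. Put $g=m^{2/3}$ and $\tau=n^{5/8-a/2}\le g$. Then $\sqrt{n/g}\,\cP(g,\tau)+\cU(n)=O^*(m^{2/3}n^{5/2})$.
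\end{lemma}

\begin{proof}
The exponent of $\cU(n)$ is at most $2+a+\frac16\le\frac52+\frac{2a}3$. It remains to show that $\cP=O^*(mn^2)$. Let $\gamma=2a/3$. Since $\gamma\le\frac{2a}{2+a}\le\frac{1+a}{2+a}$, both $\Tmat(mn,n,g)$ and $\Tmat(m,n^2,g)$ are $O^*(mn^2)$. The term $\Tmat(n,ng,n)$ dominates $\Tmat(m,ng,m)$, and its exponent is at most $2+\gamma+\frac15\le2+a$. The terms $gmn\tau$ and $gn^\omega/\tau$ have exponent at most $\frac{13}8+\frac{7a}6\le2+a$. Finally, $\sqrt{g\tau}\le\sqrt n$, so the last term is $O^*(gn^2)$.
\end{proof}

\section{Main Theorem}

The assumptions and the accuracy guarantee below are those of \cite[Theorem 4.1]{JKLPS20}. In all our proofs, $m\le n^2$ is used only as an upper bound on the number of constraints.

\begin{theorem}[Main result, formal]\label{thm:main}
Suppose that the primal problem in Definition~\ref{def:sdp} is feasible, with value $\mathsf{OPT}$, and that every feasible $X$ has $\|X\|_\op\le R$. Let $0<\delta\le0.01$, and let $1\le\tau\le g\le\min\{m,n\}$ be integers. There is a randomized algorithm with expected runtime
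\[
O^*\Big(\big(\sqrt{n/g}\;\cP(g,\tau)+\cU(n)\big)\log(n/\delta)\Big)
\]
whose output $X\succeq0$ always satisfies
\begin{equation}\label{eq:acc}
\ip CX\ge\mathsf{OPT}-\delta\|C\|_\op R,\qquad
\sum_i|\ip{A_i}X-b_i|\le4n\delta\Big(R\sum_i\|A_i\|_1+\|b\|_1\Big).
\end{equation}
\end{theorem}

Theorem~\ref{thm:informal} follows from this and Lemmas~\ref{lem:large} and~\ref{lem:small}. For the bound $n^{25/8}$, use $n$ as the upper bound on the number of constraints. The rest of the paper proves Theorem~\ref{thm:main}.

\section{Approximate Central Path via Stochastic Recentering}\label{sec:recenter}

\subsection{Main result for recentering}

\begin{theorem}[Recentering]\label{thm:recenter}
Fix a frame, a real number $t$, integers $1\le\tau_0\le h\le\min\{m,n\}$, and $V_\ini\in\Sn$ with $\|V_\ini\|_\op\le1$. If $D(e^{V_\ini},X(t))\le h$, then with probability at least $1-7/\Lambda$, Algorithm~\ref{alg:recenter} returns $X$ with $D(X,X(t))\le h/\Lambda$.
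\end{theorem}

For $V\in\Sn$ we write $X=e^V$, $S=e^{-V}$, $U=X-S$ and $Y=X+S$. These four matrices carry any subscript or superscript that $V$ carries. Let $V^*=\log X(t)$. The parameters are
\[
\Gamma=\Lambda^3h,\qquad\eta=\Lambda^{-12}/\Gamma,\qquad T=\Lambda^{19}h,\qquad p=\Lambda^4\eta,\qquad k=\lceil\sqrt{\Gamma\tau_0}\,\rceil.
\]
Let $\tau_\ell=2^\ell\tau_0$, and let $q\ge0$ be the least index with $\tau_q\ge h$. Put $w_\ell=1/(4\tau_\ell)$ and $w=\sum_{\ell=0}^qw_\ell\le\frac12$. Let $\exp_\Lambda$ be the Taylor polynomial of $\exp$ of degree $10\Lambda$. The algorithm uses three subroutines.
\begin{itemize}
\item $\Est_\tau(M)$, constructed in Section~\ref{sec:sampling}, returns $\cA(M+E)$ for an error matrix $E\in\Sn$. For any nonzero \emph{test matrix} $M'$ determined before the call, w.h.p.
\begin{equation}\label{eq:est}
\|E\|_F^2+\tau\|E\|_\op^2+m\frac{\ip{M'}E^2}{\|M'\|_F^2}\le\frac{\|M\|_F^2}\tau.
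\end{equation}
The test matrix appears only in the analysis.
\item $\textsc{LowRank}(M)$ returns $M-(I-\Pi)M(I-\Pi)$, with $\Pi$ as in Fact~\ref{fact:hmt}.
\item $\textsc{Sample}(Z)$ selects each index $\alpha$ independently with probability $p$. It returns the sum of $Z_\alpha Q_\alpha/p$ over the selected indices that satisfy $|Z_\alpha|\le\Lambda^4\sqrt n$.
\end{itemize}

\begin{algorithm}[t]
\caption{Recentering}\label{alg:recenter}
\begin{algorithmic}[1]
\State $\wt V\gets V_\ini$; for $0\le\ell\le q$, set $V_\ell\gets V_\ini$ and $u_\ell\gets\cA(Y_\ini)$ \Comment{Anchors}
\For{$T$ steps}
\State $V\gets(1-w)\wt V+\sum_\ell w_\ell V_\ell$
\State $\Delta_X\gets\textsc{LowRank}(\exp_\Lambda(V)-X_0)$,\quad$\Delta_S\gets\textsc{LowRank}(\exp_\Lambda(-V)-S_0)$
\State $y\gets H^{-1}\big(u_0+\Est_{\tau_0}(\Delta_X+\Delta_S)-e^tb\big)$\label{line:fresh}
\State $\wt V\gets V-\eta\,\textsc{Sample}(Z)$, where $Z=\cA^*y-S_0-\Delta_S-e^tP^\perp C$ \Comment{$Z$ is implicit}
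\State Draw $j\in\{-1,0,\dots,q\}$ with $\Pr[j\ge\ell]=1/\tau_\ell$ for $0\le\ell\le q$
\If{$j\ge0$} \Comment{Refresh anchors}
\State Compute $X=e^V$ and $S=e^{-V}$ exactly
\State $u\gets\cA(Y)$ if $j=q$, and $u\gets u_{j+1}+\Est_{\tau_j}(Y-Y_{j+1})$ otherwise
\State For $0\le\ell\le j$, set $(V_\ell,X_\ell,S_\ell,u_\ell)\gets(V,X,S,u)$
\EndIf
\EndFor
\State \Return $e^V$ for the iterate $V$ of a uniformly random step
\end{algorithmic}
\end{algorithm}

\subsection{The residual}

Write $D=D(X,X^*)$. By \eqref{eq:path}, the residual has two equivalent forms:
\begin{equation}\label{eq:rho}
\rho:=P(X-X^*)-P^\perp(S-S^*)=\cA^*H^{-1}(\cA(Y)-e^tb)-S-e^tP^\perp C.
\end{equation}

\begin{lemma}\label{lem:rho}
There is an absolute constant $0<c_1\le1/3$ such that the following hold for all $V\in\Sn$.
\begin{enumerate}
\item $\ip{U-U^*}\rho=\|\rho\|_F^2+D$.
\item $|\ip{U-U^*}{PE}|\le\|\rho\|_F\|E\|_F+|\ip{S-S^*}E|$ for all $E\in\Sn$.
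\item The pair $(X-\rho,S+\rho)$ satisfies the linear conditions in \eqref{eq:path}.
\item If $\|V\|_\op\le1$, then $U^*-U=L+L'$ with $\|L\|_1\lesssim D$ and $\|L'\|_F\lesssim\sqrt D$.
\item If $\|V\|_\op\le1$, then $D\le1/\Lambda$ implies $\|\rho\|_F\le c_1$, and $\|\rho\|_F\le c_1$ implies $D\le1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding gives $\ip{U-U^*}\rho=\|\rho\|_F^2-\ip{X-X^*}{S-S^*}$, and the last inner product equals $-D$. This proves Part 1. For Part 2,
\[
\ip{U-U^*}{PE}=\ip{P(X-X^*)+P^\perp(S-S^*)}E-\ip{S-S^*}E,
\]
and the first argument on the right has Frobenius norm $\|\rho\|_F$. Part 3 holds because $P(X-\rho)=PX^*$ and $P^\perp(S+\rho)=P^\perp S^*$.

For Part 4, let $M=X^{-1/2}X^*X^{-1/2}$ and $f(x)=x+1/x-2$, so that $D=\tr f(M)$. Write $x-1=\max\{x-2,0\}+\min\{x-1,1\}$. The first term is at most $f(x)$, and the square of the second is at most $2f(x)$. Apply this splitting to $X^*-X=X^{1/2}(M-I)X^{1/2}$ and to $S^*-S=S^{1/2}(M^{-1}-I)S^{1/2}$.

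Parts 1 and 4 give $\|\rho\|_F^2+D\lesssim\|\rho\|_F(D+\sqrt D)$. Thus $\|\rho\|_F\lesssim D+\sqrt D$. If $\|\rho\|_F$ is below a small constant, the same inequality gives $\sqrt D\lesssim\|\rho\|_F$. Part 5 follows.
\end{proof}

\subsection{The potential function}

Let $F(V)=\tr(e^V+e^{-V})$, whose gradient is $U$. Define
\[
\beta(V',V)=F(V')-F(V)-\ip U{V'-V},\qquad\Phi(V)=\beta(V,V^*).
\]
Since $2\cosh x-x^2$ is convex, $\beta(V',V)\ge\|V'-V\|_F^2$. Call $V$ \emph{good} if $\Phi(V)\le4\Gamma$. In particular, $V^*$ is good. We use the following pair of dual norms:
\[
\|E\|_\Gamma^2=\|E\|_F^2+\Gamma\|E\|_\op^2,\qquad
(\|M\|_\Gamma^*)^2=\min_{M=L+L'}\big(\|L\|_1^2/\Gamma+\|L'\|_F^2\big).
\]
They satisfy $\|M\|_\Gamma^*\le\|M\|_F\le\sqrt{2\Gamma}\,\|M\|_\Gamma^*$.

\begin{lemma}\label{lem:good}
Under the hypotheses of Theorem~\ref{thm:recenter}:
\begin{enumerate}
\item $\Phi(V_\ini)\lesssim h\log n$.
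\item If $V$ is good, then $\|V\|_\op\le\Lambda$, $\tr Y\lesssim\Lambda^3n$, and $\ip Y{E^2}\lesssim\|E\|_\Gamma^2$ for all $E\in\Sn$.
\item If $V$ and $V'$ are good, then $\|X-X'\|_\Gamma^*+\|S-S'\|_\Gamma^*\lesssim\sqrt{\min\{\Gamma,\beta(V',V)\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rho}(4), every $V$ satisfies
\begin{equation}\label{eq:pair}
|\ip{U^*-U_\ini}{V-V_\ini}|\lesssim h(1+\|V\|_\op)+\sqrt h\,\|V-V_\ini\|_F.
\end{equation}
For $V=V^*$, the left side is $J=\beta(V_\ini,V^*)+\beta(V^*,V_\ini)$. Also $\|V^*\|_\op\le1+\log(h+2)$. Hence $J\lesssim h\log n+\sqrt{hJ}$, which proves Part 1.

Now let $V$ be good, and put $\Psi=\beta(V,V_\ini)$. Define $\psi(x)=e^{|x|}-e|x|$ for $|x|\ge1$, and $\psi(x)=0$ otherwise. Both $\psi$ and $2\cosh-\psi$ are convex and $C^1$, and $\psi(V_\ini)=\psi'(V_\ini)=0$. Therefore $\tr\psi(V)\le\Psi$. For $|x|\ge3$ we have $e^{|x|}\le2\psi(x)$, and so
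\begin{equation}\label{eq:spike}
\|V\|_\op\le3+\log(1+2\Psi),\qquad Y\preceq2e^3I+4\psi(V).
\end{equation}
Combine \eqref{eq:pair} with the identity $\Psi=\Phi(V)-\Phi(V_\ini)+\ip{U^*-U_\ini}{V-V_\ini}$. This gives
\[
\Psi\lesssim\Gamma+h\log(1+2\Psi)+\sqrt{h\Psi}.
\]
Since $\log(1+2\Psi)\le\log(1+2\Gamma)+\Psi/\Gamma$ and $\Gamma=\Lambda^3h$, we conclude that $\Psi\lesssim\Gamma$. Part 2 now follows from \eqref{eq:spike} and $h\le n$.

For Part 3, write $e^x=\psi(x)\mathbf 1_{x>1}+f(x)$, where $f$ is $e$-Lipschitz. Then $X-X_\ini$ is the sum of a matrix of nuclear norm at most $\Psi$ and the matrix $f(V)-f(V_\ini)$, whose Frobenius norm is at most $e\sqrt\Psi$. So $\|X-X_\ini\|_\Gamma^*\lesssim\sqrt\Gamma$. The same holds for $V'$, which proves the bound $\sqrt\Gamma$.

Suppose next that $0<\beta:=\beta(V',V)<\Gamma$. Take any $E$ with $\|E\|_\Gamma^2=\beta$, so that $\|E\|_\op\le1$. By Fact~\ref{fact:trace},
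\[
\tr X+\ip X{V'+E-V}\le\tr e^{V'+E}\le\tr X'+\ip{X'}E+\ip{X'}{E^2}.
\]
The Bregman divergence of $\tr e^V$ is at most that of $F$. Rearranging and using Part 2 therefore gives $\ip{X-X'}E\le\beta+\ip{X'}{E^2}\lesssim\beta$. Thus $\|X-X'\|_\Gamma^*\lesssim\sqrt\beta$. The argument for $S$ is symmetric.
\end{proof}

\subsection{Accuracy of the approximate residual}

\begin{lemma}\label{lem:lowrank}
We always have $\|\textsc{LowRank}(M)\|_F\le\|M\|_F$, and w.h.p.
\[
\|\textsc{LowRank}(M)-M\|_\Gamma\lesssim\sqrt{\Gamma/\tau_0}\,\|M\|_\Gamma^*.
\]
\end{lemma}

\begin{proof}
For fixed $\Pi$, the output is an orthogonal projection of $M$, which gives the first claim. Let $s=\|M\|_\Gamma^*$, and note that $\Lambda\le k\le\Gamma$. Write $M=L+L'$ with $\|L\|_1\le s\sqrt\Gamma$ and $\|L'\|_F\le s$. Truncating $L$ to rank $i\le\Gamma$ shows that $\sum_{j>i}\sigma_j(M)^2\le4s^2\Gamma/i$. Taking $i=\lceil k/2\rceil$ gives $\sigma_{k+1}\lesssim s\sqrt\Gamma/k$.

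By Fact~\ref{fact:hmt}, w.h.p. the matrix $N=(I-\Pi)M(I-\Pi)$ has $\|N\|_\op\lesssim s\sqrt\Gamma/k$. Its singular values are at most those of $M$, so
\[
\|N\|_F^2\le k\|N\|_\op^2+\sum_{j>k}\sigma_j(M)^2\lesssim s^2\Gamma/k.
\]
Hence $\|N\|_\Gamma\lesssim s\Gamma/k\le s\sqrt{\Gamma/\tau_0}$.
\end{proof}

By induction on the steps, the algorithm maintains
\[
u_\ell=\cA\Big(Y_\ell+\sum_{\ell\le i<q}E_i\Big).
\]
Here each $E_i$ is either zero or the error of a call $\Est_{\tau_i}(Y_i-Y_{i+1})$ on the \emph{current} anchors. This is because refreshing anchor $i+1$ also refreshes anchor $i$. For that call we use the test matrix $S_i-S^*$. Let $E_{-1}$ be the error of the call in Line~\ref{line:fresh}, with test matrix $S-S^*$, and put $S_{-1}=S$ and $\tau_{-1}=\tau_0$.

We analyze an idealized process in which any call that violates \eqref{eq:est} or Lemma~\ref{lem:lowrank} is replaced by one with zero error. There are $O(T)$ calls, so the two processes coincide with probability at least $1-1/\Lambda$. At each step, define
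\[
\cE=(1-w)\Phi(\wt V)+\frac14\sum_{\ell=0}^q\Phi(V_\ell),\qquad
d=\Lambda^{-17}+\sum_{\ell=0}^q\frac{\beta(V_\ell,V)}{\tau_\ell},
\]
using the values of $\wt V$ and the anchors at the start of the step. Since $V$ is their weighted average,
\begin{align}
(1-w)\Phi(\wt V)+\sum_\ell w_\ell\Phi(V_\ell)
&=\Phi(V)+(1-w)\beta(\wt V,V)+\sum_\ell w_\ell\beta(V_\ell,V)\notag\\
&\ge\Phi(V)+\frac{d-\Lambda^{-17}}4.\label{eq:avg}
\end{align}

\begin{lemma}\label{lem:error}
If $\cE\le\Gamma$, then $V$ is good, $d\le5\Gamma$, and
\[
\|Z-\rho\|_F^2\lesssim\Lambda^2\Gamma d,\qquad
|\ip{U-U^*}{Z-\rho}|\le\tfrac12\|\rho\|_F^2+O(\Lambda^{11}\Gamma d).
\]
\end{lemma}

\begin{proof}
The left side of \eqref{eq:avg} is at most $\cE$. So $V$ is good and $d\le5\Gamma$. The anchors are good by the definition of $\cE$. Lemma~\ref{lem:good}(3) gives
\begin{equation}\label{eq:close}
\|X-X_\ell\|_\Gamma^*+\|S-S_\ell\|_\Gamma^*\lesssim\sqrt{\tau_\ell d},\qquad
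\|X-X^*\|_\Gamma^*+\|S-S^*\|_\Gamma^*+\|S_\ell-S^*\|_\Gamma^*\lesssim\sqrt\Gamma.
\end{equation}
Put $N_X=\Delta_X-(X-X_0)$ and $N_S=\Delta_S-(S-S_0)$. By \eqref{eq:rho},
\begin{equation}\label{eq:zeta}
Z-\rho=P\Big(N_X+N_S+\sum_{\ell=-1}^{q-1}E_\ell\Big)-N_S,
\end{equation}
which has at most $\Lambda$ terms.

\emph{Low-rank errors.} Since $\|V\|_\op\le\Lambda$, replacing $e^{\pm V}$ by $\exp_\Lambda(\pm V)$ causes a Frobenius error of at most $\sqrt n\,e^\Lambda(e/10)^{10\Lambda}\le\sqrt d$. Lemma~\ref{lem:lowrank} and \eqref{eq:close} then give $\|N\|_\Gamma^2\lesssim\Gamma d$ for $N\in\{N_X,N_S\}$. Hence $|\ip{S-S^*}N|$ and $|\ip{U-U^*}N|$ are $O(\Gamma\sqrt d)$. They also give $\|\Delta_X+\Delta_S\|_F^2\lesssim\Gamma\tau_0d$.

\emph{Sampling errors.} For $0\le\ell<q$, the triangle inequality through $Y$ gives $\|Y_\ell-Y_{\ell+1}\|_F^2\lesssim\Gamma\tau_\ell d$. So for every $\ell\ge-1$, the right side of \eqref{eq:est} is $O(\Gamma d)$. Each test matrix has Frobenius norm $O(\Gamma)$. Using $\tau_\ell\le\Gamma\le\Lambda^3m$, we obtain
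\[
\|E_\ell\|_F^2\lesssim\Gamma d,\qquad\|E_\ell\|_\Gamma^2\lesssim\Gamma^2d/\tau_\ell,\qquad\ip{S_\ell-S^*}{E_\ell}^2\lesssim\Lambda^3\Gamma^2d.
\]
Splitting $S-S^*=(S-S_\ell)+(S_\ell-S^*)$ and using \eqref{eq:close} yields
\[
|\ip{S-S^*}{E_\ell}|\lesssim\Gamma d+\Lambda^{3/2}\Gamma\sqrt d.
\]

Summing over \eqref{eq:zeta} proves the Frobenius bound. By Lemma~\ref{lem:rho}(2), we also get
\[
|\ip{U-U^*}{Z-\rho}|\lesssim\Lambda\big(\|\rho\|_F\sqrt{\Gamma d}+\Gamma d+\Lambda^{3/2}\Gamma\sqrt d\,\big).
\]
To finish, apply the AM--GM inequality to the first term, and use $\sqrt d\le\Lambda^{17/2}d$ in the last.
\end{proof}

\subsection{Decrease of the potential}

\begin{lemma}\label{lem:step}
If $\cE\le\Gamma$ at the start of a step, then the next value satisfies $\E[\cE_\new]\le\cE-\eta D/2+\Lambda^{-17}$.
\end{lemma}

\begin{proof}
Condition on $Z$. By \eqref{eq:close} we have $\|\rho\|_F\lesssim\Gamma$, so Lemma~\ref{lem:error} gives $\|Z\|_F\lesssim\Lambda\Gamma$. In particular, $\eta\|Z\|_F\le1$. Let $\bar Z$ be $Z$ with the coefficients of magnitude above $\Lambda^4\sqrt n$ deleted, and let $\bar V=V-\eta\bar Z$.

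\emph{Truncation.} Each deleted coefficient has $|Z_\alpha|\le Z_\alpha^2/(\Lambda^4\sqrt n)$, and $\|Q_\alpha\|_\op=n^{-1/2}$. So $\|Z-\bar Z\|_\op\le\|Z\|_F^2/(\Lambda^4n)$. Also $\|U-U^*\|_1\le\tr Y+\tr Y^*\lesssim\Lambda^3n$. Hence $|\ip{U-U^*}{Z-\bar Z}|\lesssim\|Z\|_F^2/\Lambda$.

\emph{Drift.} Fact~\ref{fact:trace} and Lemma~\ref{lem:good}(2) give
\[
\Phi(\bar V)\le\Phi(V)-\eta\ip{U-U^*}{\bar Z}+O(\eta^2\Gamma\|Z\|_F^2).
\]

\emph{Noise.} Let $\chi_\alpha$ indicate that $\alpha$ is selected. Then $\wt V_\new=\bar V+\sum_\alpha N_\alpha$, where $N_\alpha=\eta(1-\chi_\alpha/p)\bar Z_\alpha Q_\alpha$. These matrices are independent and centered, and $\|N_\alpha\|_\op\le1$. Since $Q_\alpha^2=I/n$,
\[
\E e^{\pm N_\alpha}\preceq\big(1+\eta^2Z_\alpha^2/(pn)\big)I.
\]
Apply Golden--Thompson to one summand at a time. This gives $\E F(\wt V_\new)\le e^vF(\bar V)$, where $v=\eta\|Z\|_F^2/(\Lambda^4n)\le1$. Moreover, $F(\bar V)\le eF(V)\lesssim\Lambda^3n$, and the linear part of $\Phi$ is unchanged in expectation. So $\E\Phi(\wt V_\new)\le\Phi(\bar V)+O(\eta\|Z\|_F^2/\Lambda)$.

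Combine the three estimates, and then use Lemma~\ref{lem:rho}(1), Lemma~\ref{lem:error} and $\eta\Gamma=\Lambda^{-12}$:
\begin{align*}
\E\Phi(\wt V_\new)-\Phi(V)&\le-\eta\ip{U-U^*}Z+O(\eta\|Z\|_F^2/\Lambda)\\
&\le-\eta D-\eta\big(\tfrac12-O(1/\Lambda)\big)\|\rho\|_F^2+O(d/\Lambda)\ \le\ -\eta D+d/8.
\end{align*}
Refreshing the anchors changes $\frac14\sum_\ell\Phi(V_\ell)$ by $\sum_\ell w_\ell(\Phi(V)-\Phi(V_\ell))$ in expectation. With \eqref{eq:avg}, this gives
\[
\E[\cE_\new]-\cE\le(1-w)\big(\E\Phi(\wt V_\new)-\Phi(V)\big)-\frac{d-\Lambda^{-17}}4\le-\frac{\eta D}2+\Lambda^{-17}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recenter}]
Let $\cE^{(s)}$ and $D^{(s)}$ be the values at step $s=0,1,\dots$. Lemma~\ref{lem:good}(1) gives $\cE^{(0)}\le\Lambda^2h$. Let $\sigma$ be the first $s$ with $\cE^{(s)}>\Gamma$, capped at $T$. By Lemma~\ref{lem:step} and optional stopping,
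\[
\E\Big[\cE^{(\sigma)}+\frac\eta2\sum_{s<\sigma}D^{(s)}\Big]\le\Lambda^2h+T\Lambda^{-17}=2\Lambda^2h.
\]
So $\Pr[\sigma<T]\le2/\Lambda$. Since $\eta T=\Lambda^4$, a uniformly random step $s$ has $\E[D^{(s)}\mathbf 1_{s<\sigma}]\le4h/\Lambda^2$. By Markov's inequality, $D^{(s)}>h/\Lambda$ with probability at most $6/\Lambda$ in total. Passing from the idealized process to the actual one costs a further $1/\Lambda$.
\end{proof}

\section{Sampling the Constraints}\label{sec:sampling}

\begin{theorem}[Estimator]\label{thm:est}
Let $1\le\tau\le\min\{m,n\}$ be an integer. There is a preprocessing step of cost $O^*(\cU(\tau)+\Tmat(m,n^2,\tau)+\Tmat(n,n\tau,n))$ that succeeds w.h.p. After it succeeds, each call $\Est_\tau(M)$ satisfies \eqref{eq:est} w.h.p. In all cases, a call takes expected time $\wt O(m(m+n)\tau+\Tmat(n,n,\tau))$.
\end{theorem}

\subsection{Balancing}

For an invertible $n\times n$ matrix $B$ and $\mu\ge0$, define
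\[
A_i^B=B^\top A_iB,\qquad\cA_B(M)=\cA(BMB^\top),\qquad G=\cA_B\cA_B^*+\mu H,
\]
\[
\wh A_i=\sum_j(G^{-1/2})_{ij}A_j^B,\qquad\Sigma=\sum_i\wh A_i^2=\sum_{i,j}(G^{-1})_{ij}A_i^BA_j^B.
\]
The Gram matrix of the $\wh A_i$ is at most $I$, so $\tr\Sigma\le m$. We also use the following monotonicity. For positive semidefinite $N$ and $M$, the matrix $\sum_{i,j}N_{ij}A_i^BMA_j^B$ is positive semidefinite. It is therefore monotone in each of $N$ and $M$.

\begin{lemma}[Balancing]\label{lem:balance}
Let $\theta=m/\tau$. Within the preprocessing time of Theorem~\ref{thm:est}, we can compute $\mu\in[0,1/m]$ and $B=I+B_1B_2^\top$, where $B_1$ and $B_2$ have $O(\Lambda\tau)$ columns, such that $\|B\|_\op\le1$ and w.h.p. $B\Sigma B^\top\preceq O(\Lambda\theta)I$.
\end{lemma}

\begin{proof}
Suppose first that $\theta\ge n$, and take $B=I$ and $\mu=0$. For a unit vector $v$, Bessel's inequality gives $v^\top\Sigma v=\sum_{i,j}\ip{\wh A_i}{ve_j^\top}^2\le n$, as required.

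Now let $\theta<n$. Start from $B=I$ and $\mu=m$, so that $\tr\Sigma\le1\le\theta$. We repeat the following round until $\mu\le1/m$. There will be at most $\Lambda$ rounds.

\emph{Estimating $\Sigma$.} For independent random signs $\epsilon_i$, the matrix $N=\sum_i\epsilon_i\wh A_i$ has $\E N^2=\Sigma$ and $\|N\|_F^2\le m$. Let $\bar\Sigma$ be the average of $\Lambda^3\tau$ independent copies of $N^2$. After conjugation by $(\Sigma+\theta I)^{-1/2}$, each copy lies between $0$ and $\tau I$ and has mean at most $I$. By Fact~\ref{fact:bern}, w.h.p. $\pm(\bar\Sigma-\Sigma)\preceq(\Sigma+\theta I)/(10\Lambda)$. Then $\Sigma'=(1+\frac1{5\Lambda})\bar\Sigma+\frac\theta2I$ satisfies
\[
\Sigma\preceq\Sigma'\preceq(1+1/\Lambda)\Sigma+\theta I.
\]

\emph{Damping.} Let $\Pi$ project onto the top $\min\{2\tau,n\}$ eigenvectors of $\Sigma'$. Since $\tr\Sigma\le m$, the remaining eigenvalues of $\Sigma'$ are at most $2\theta$. Put
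\[
\Theta=I-\Pi/2,\qquad B_\new=B\Theta,\qquad\mu_\new=\mu/16.
\]
We have $\|\Theta M\Theta\|_F\ge\|M\|_F/4$ for every $M$, so $G_\new\succeq G/16$. Together with $\Theta^2\preceq I$, monotonicity gives $\Sigma_\new\preceq16\,\Theta\Sigma\Theta$. Since $\Theta$ commutes with $\Sigma'$,
\begin{align*}
B_\new\Sigma_\new B_\new^\top&\preceq16B\Theta^2\Sigma'\Theta^2B^\top=B\big(16(I-\Pi)\Sigma'+\Pi\Sigma'\big)B^\top\\
&\preceq32\theta I+B\Sigma'B^\top\ \preceq\ 33\theta I+(1+1/\Lambda)B\Sigma B^\top.
\end{align*}
After at most $\Lambda$ rounds, this recursion gives the claimed bound. Each round adds at most $2\tau$ columns to $B_1$ and $B_2$.

\emph{Cost.} Lemma~\ref{lem:frame} below provides the $A_i^B$ and their Gram matrix in time $O^*(\cU(\tau))$. Computing $G^{-1/2}$ costs $O^*(m^\omega)$, which is $O^*(\cU(\tau))$ because $n\tau>m$. Forming all copies of $N$ costs $\wt O(\Tmat(m,n^2,\tau))$. Summing their squares costs $\wt O(\Tmat(n,n\tau,n))$.
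\end{proof}

\subsection{The estimator}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
\emph{Preprocessing.} Apply Lemma~\ref{lem:balance}. Store the matrices $A_iB_1$ and the vectors $a_\alpha=\cA_B(Q_\alpha)$. The leverage scores $l_\alpha=a_\alpha^\top G^{-1}a_\alpha$ sum to at most $m$. They are the variances of the Pauli coefficients of $\sum_i\epsilon_i\wh A_i$ for standard Gaussian $\epsilon_i$. When $B=I$ and $\mu=0$, we generate this matrix by applying $P$ to a standard Gaussian element of $\Sn$, which avoids computing $G^{-1/2}$. From $\Lambda$ samples we obtain estimates $\wt l_\alpha\in[l_\alpha/2,2l_\alpha]$ w.h.p., in time $\wt O(mn^2)$.

\emph{A call.} Assume that $M\ne0$, and let $K=\Lambda^4m\tau$. Select each $\alpha$ independently with probability
\[
p_\alpha=\min\Big\{1,\ K\Big(\frac{M_\alpha^2}{\|M\|_F^2}+\frac{\wt l_\alpha}{\sum_{\alpha'}\wt l_{\alpha'}}\Big)\Big\},
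\]
and return
\[
\cA(M-BMB^\top)+\sum_{\alpha\text{ selected}}M_\alpha a_\alpha/p_\alpha.
\]
The sum has at most $2K$ terms in expectation, each of cost $O(m)$. For the first term, write $BMB^\top-M=B_1N^\top+NB_1^\top$ with $N=MB_2+\frac12B_1B_2^\top MB_2$. Its image under $\cA$ has entries $2\ip{A_iB_1}N$. This proves the time bound.

\emph{The error.} The output is $\cA(M)+\sum_\alpha\xi_\alpha a_\alpha$, where $\xi_\alpha=(\chi_\alpha/p_\alpha-1)M_\alpha$ and $\chi_\alpha$ indicates selection. Only indices with $0<p_\alpha<1$ contribute. Put $\sigma^2=\|M\|_F^2/K$. For these indices,
\[
\E\xi_\alpha^2\le\frac{M_\alpha^2}{p_\alpha}\le\sigma^2,\qquad
\xi_\alpha^2l_\alpha\le\frac{M_\alpha^2}{p_\alpha}\cdot\frac{l_\alpha}{p_\alpha}\le\sigma^2\cdot\frac{4m}K\le\sigma^2.
\]
So $z=\sum_\alpha\xi_\alpha G^{-1/2}a_\alpha$ is a sum of independent centered vectors of length at most $\sigma$, and its covariance is at most $\sigma^2I$. By Fact~\ref{fact:bern}, each fixed unit vector $u$ has $|u^\top z|\le\Lambda\sigma$ w.h.p. In particular, $\|z\|_2^2\le\Lambda^2m\sigma^2$ w.h.p. Define
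\[
E=\sum_iz_iB\wh A_iB^\top+\mu\,\cA^*G^{-1/2}z.
\]
Then $\cA(E)=(\cA_B\cA_B^*+\mu H)G^{-1/2}z=\sum_\alpha\xi_\alpha a_\alpha$, so the output is indeed $\cA(M+E)$.

The two terms of $E$ have Frobenius norm at most $\|z\|_2$ and $\sqrt\mu\,\|z\|_2$, respectively. So the linear map $z\mapsto E$ has norm at most $2$. Hence, w.h.p.,
\[
\|E\|_F^2\le4\Lambda^2m\sigma^2,\qquad|\ip{M'}E|\le2\Lambda\sigma\|M'\|_F.
\]

For the operator norm, the second term of $E$ contributes at most $\sqrt\mu\,\|z\|_2\le\Lambda\sigma$. For the first term, let $N_i=B\wh A_iB^\top$. Then $\sum_iN_i^2\preceq B\Sigma B^\top\preceq O(\Lambda\theta)I$. Also $(\sum_iu_iN_i)^2\preceq\|u\|_2^2\sum_iN_i^2$ for every vector $u$. Thus $\sum_iz_iN_i$ is a sum over $\alpha$ of independent centered matrices of norm $O(\sigma\sqrt{\Lambda\theta})$, and its matrix variance is $O(\sigma^2\Lambda\theta)$. Fact~\ref{fact:bern} gives $\|E\|_\op^2\lesssim\Lambda^3\theta\sigma^2$ w.h.p.

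The left side of \eqref{eq:est} is therefore $O(\Lambda^3m\sigma^2)=O(1/\Lambda)\,\|M\|_F^2/\tau$.
\end{proof}

\section{Low-rank Update}

This section combines calls to Algorithm~\ref{alg:recenter} into a path-following method.

\begin{theorem}[Path following]\label{thm:path}
Suppose that both problems are strictly feasible and that $D(I,X(0))\le1/100$. Let $1\le\tau\le g\le\min\{m,n\}$ be integers, and let $t_{\max}\ge1$. A randomized algorithm finds a feasible primal-dual pair with gap at most $2ne^{-2t_{\max}}$ in expected time $O^*\big(t_{\max}(\sqrt{n/g}\,\cP(g,\tau)+\cU(n))\big)$.
\end{theorem}

We prove correctness here and bound the runtime in Section~\ref{sec:time}. The next lemma is the Hessian update of \cite{JKLPS20,HJSTZ22}, stated for frames.

\begin{lemma}\label{lem:frame}
Let $B=I+B_1B_2^\top$ be invertible, with $B_1,B_2\in\R^{n\times r}$. From a frame $W$ we can compute the frame $WB$ in time $O^*(\cU(r))$.
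\end{lemma}

\begin{proof}
By stacking, we can multiply $m$ matrices of size $n\times n$ by a common $n\times r$ matrix, or on either side by $B$, in time $O(\Tmat(mn,n,r))$. This gives the scaled data.

Write $M=BB^\top=I+N_1N_2^\top$, where $N_1$ and $N_2$ have $2r$ columns. The new Gram matrix has entries
\[
\tr(A_iMA_jM)=H_{ij}+\ip{A_iN_1}{A_jN_2}+\ip{MA_iN_2}{A_jN_1}.
\]
The correction is the product of an $m\times4nr$ matrix and a $4nr\times m$ matrix. If $4nr\ge m$, invert the new Gram matrix directly. Otherwise use the Woodbury identity. Both cost $O^*(\Tmat(m,nr,m))$.
\end{proof}

Say that $W$ \emph{$\kappa$-fits} $X$ if $\rk_\kappa(WW^\top,X)=0$. Equivalently, the representation of $X$ in the frame $W$ is $e^V$ with $\|V\|_\op\le\kappa$. To \emph{refit} $W$ to $X$ with tolerance $\kappa$, diagonalize $W^{-1}XW^{-\top}=\sum_ix_iv_iv_i^\top$ and apply Lemma~\ref{lem:frame} with
\[
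B=I+\sum_{i:\,|\log x_i|>\kappa}(\sqrt{x_i}-1)v_iv_i^\top.
\]
The new frame $\kappa$-fits $X$, and the update has rank $\rk_\kappa(WW^\top,X)$. We retain the old frame.

Let $\Delta=\frac12\sqrt{g/n}$ and $t_k=k\Delta$. We construct points $\wh X_k$ and frames $W_k$, starting from $\wh X_0=W_0=I$, with the invariant
\begin{equation}\label{eq:inv}
D(\wh X_k,X(t_k))\le1/100,\qquad W_k\text{ $\tfrac12$-fits }\wh X_k.
\end{equation}

\paragraph{The next point.}
An \emph{attempt} starts from $X=\wh X_k$ and runs through $h=g,\lceil g/2\rceil,\dots,1$. For each $h$, it refits $W_k$ to $X$ with tolerance $1$. It then replaces $X$ by the output of Algorithm~\ref{alg:recenter}, run in the refitted frame with $t=t_{k+1}$ and $\tau_0=\min\{\tau,h\}$.

At the end, the attempt refits $W_k$ to $X$ once more with tolerance $1$ and computes $\rho$ exactly from \eqref{eq:rho}. It accepts if $\|\rho\|_F\le c_1$. The attempt is abandoned if any refit would have rank above $32g$. We repeat attempts until one accepts, and let $\wh X_{k+1}$ be its final point.

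\begin{lemma}\label{lem:attempt}
Assume \eqref{eq:inv}. An attempt accepts with probability at least $1/2$, and every accepted point satisfies $D(X,X(t_{k+1}))\le1/100$.
\end{lemma}

\begin{proof}
The second claim is Lemma~\ref{lem:rho}(5). By \eqref{eq:cosh}, $D(X(t_k),X(t_{k+1}))\le0.26g$. Lemma~\ref{lem:div}(1) then gives $D(\wh X_k,X(t_{k+1}))\le g$. Whenever $D(X,X(t_{k+1}))\le g$, Lemma~\ref{lem:div}(2) gives
\[
\rk_1(W_kW_k^\top,X)\le\rk_{1/4}(\wh X_k,X(t_{k+1}))+\rk_{1/4}(X(t_{k+1}),X)\le32g.
\]
So as long as the calls succeed, the attempt is not abandoned, and each call meets the hypotheses of Theorem~\ref{thm:recenter}. There are $O(\log n)$ calls, so all succeed with probability at least $1/2$. In that case the final divergence is at most $1/\Lambda$, and the attempt accepts by Lemma~\ref{lem:rho}(5).
\end{proof}

\paragraph{The next frame.}
Choose $j_0$ with $1/\Delta\le2^{j_0}<2/\Delta$. Let $\nu(k)$ be the number of ones in the binary expansion of $k\bmod2^{j_0}$. If $2^{j_0}$ divides $k$, obtain $W_k$ by refitting $W_0$ to $\wh X_k$ with tolerance $0$. Otherwise, let $2^j$ be the largest power of two dividing $k$. Obtain $W_k$ by refitting $W_{k-2^j}$ to $\wh X_k$ with tolerance $\nu(k)/\Lambda$. Since $\nu(k)\le j_0\le\Lambda/2$, the invariant \eqref{eq:inv} is preserved.

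\begin{lemma}\label{lem:rank}
In the second case, the update has rank $O(\Lambda^24^jg)$.
\end{lemma}

\begin{proof}
Let $k'=k-2^j$. The frame $W_{k'}$ fits $\wh X_{k'}$ with tolerance $\nu(k')/\Lambda=(\nu(k)-1)/\Lambda$. By Lemma~\ref{lem:div}(2), the rank is at most
\[
\rk_{1/\Lambda}(\wh X_{k'},\wh X_k)\le9\Lambda^2\big(0.02+D(X(t_{k'}),X(t_k))\big).
\]
Now apply \eqref{eq:cosh}, using $2^j\Delta\le1$.
\end{proof}

\paragraph{The output.}
Stop at the first $t=t_k\ge t_{\max}$. In the frame of the last acceptance test, $\|V\|_\op\le1$ and $\|\rho\|_F\le1/3<1/e$. So $X-\rho$ and $S+\rho$ are positive definite. By Lemma~\ref{lem:rho}(3), the pair $e^{-t}(X-\rho)$, $e^{-t}(S+\rho)$ is feasible. Its gap is
\[
e^{-2t}\big(n+\ip U\rho-\|\rho\|_F^2\big)\le2ne^{-2t}.
\]
We return this pair in the original coordinates.

\section{Runtime Analysis}\label{sec:time}

\begin{lemma}\label{lem:cost}
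Algorithm~\ref{alg:recenter} takes expected time $O^*(\cP(h,\tau_0))$, whether or not $D(e^{V_\ini},X(t))\le h$.
\end{lemma}

\begin{proof}
Preprocessing the $O(\log n)$ estimators fits within the first three terms of $\cP$. So does computing $\cA(Y_\ini)$, $P^\perp C$ and the Pauli coefficients of the $A_i$. There are $\wt O(h)$ steps. Up to $n^{o(1)}$ factors, the expected costs within one step are as follows.
\begin{itemize}
\item $\textsc{LowRank}$ needs only products of its argument with $n\times2k$ matrices. Using Horner's rule for $\exp_\Lambda$, it costs $\Tmat(n,n,\sqrt{h\tau_0})$.
\item Line~\ref{line:fresh} costs $m(m+n)\tau_0+\Tmat(n,n,\tau_0)$.
\item $\textsc{Sample}$ transforms the explicit part of $Z$ and evaluates $O(pn^2)$ coefficients of $\cA^*y$. This costs $n^2+mn^2/h$.
\item Exact exponentials are computed with probability $1/\tau_0$, which contributes $n^\omega/\tau_0$.
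\item A refresh at level $j<q$ has probability at most $1/\tau_j$ and costs $\tau_j(m(m+n)+n^2)$. A refresh at level $q$ has probability at most $1/h$ and costs $mn^2$.
\end{itemize}
Multiplying by the number of steps proves the lemma.
\end{proof}

\begin{proof}[Proof of the runtime in Theorem~\ref{thm:path}]
For $h\le g$ we have $\cP(h,\min\{\tau,h\})\lesssim\cP(g,\tau)$. Each refit within an attempt has rank at most $32g$. So an attempt has expected cost $O^*(\cP(g,\tau))$. There are $O(t_{\max}\sqrt{n/g})$ phases, and by Lemma~\ref{lem:attempt} each needs at most two attempts in expectation.

It remains to count the frames $W_k$. The initial frame and the $O(t_{\max})$ refits of $W_0$ cost $O^*(\cU(n))$ each. For $j<j_0$, put $r=4^jg\le4n$. There are $O(t_{\max}\sqrt{n/r})$ updates with this value of $j$. By Lemma~\ref{lem:rank}, each costs $O^*(\cU(r))$. The exponent of $\sqrt{n/r}\,\cU(r)$ is convex in $\log r$. Its maximum over $g\le r\le4n$ is therefore $O^*(\sqrt{n/g}\,\cU(g)+\cU(n))$. Summing over the $O(\log n)$ values of $j$ completes the proof.
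\end{proof}

\section{Initialization}\label{sec:init}

We use the following reduction. Let $L=\|C\|_\op$, or $L=1$ if $C=0$.

\begin{lemma}[{\cite[Lemma 9.1]{JKLPS20}}]\label{lem:init}
Under the assumptions of Theorem~\ref{thm:main}, consider the SDP of size $n+2$ with data
\begin{gather*}
\bar A_i=\diag(A_i,\,0,\,b_i/R-\tr A_i)\quad(i\le m),\qquad\bar A_{m+1}=\diag(I_n,1,0),\\
\bar b=(b/R,\,n+1),\qquad\bar C=\diag(\delta C/L,\,0,\,-1).
\end{gather*}
The identity is primal feasible, and $\bar S=\diag(I_n-\delta C/L,1,1)$ is a feasible dual slack. For any feasible pair with gap at most $\delta^2$, the leading $n\times n$ block of the primal matrix, multiplied by $R$, satisfies \eqref{eq:acc}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $\delta$ by $\min\{\delta,c_1/\sqrt n\}$, which only strengthens \eqref{eq:acc}, and apply Lemma~\ref{lem:init}. Pad the size to a power of two by appending a zero block to each $\bar A_i$ and a block $-I$ to $\bar C$. The constraints remain linearly independent. The leading blocks of a feasible pair for the padded program form a feasible pair for the unpadded one, with no larger gap.

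In the padded program, $I$ and $\diag(\bar S,I)$ are strictly feasible. At $t=0$ and $V=0$, the residual is therefore $\rho=P^\perp(\diag(\bar S,I)-I)$, and $\|\rho\|_F\le\delta\sqrt n\le c_1$. Lemma~\ref{lem:rho}(5) gives $D(I,X(0))\le1/100$. Theorem~\ref{thm:path} with $t_{\max}=O(\log(n/\delta))$ now produces a feasible pair with gap at most $\delta^2$. Both $m$ and $n$ have grown by at most a constant factor, so the runtime is as claimed.
\end{proof}

\begin{thebibliography}{JKLPS20}\small
\bibitem[AK07]{AK07} S. Arora and S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
\bibitem[AM22]{AM22} A. Alacaoglu and Y. Malitsky. Stochastic variance reduction for variational inequality methods. COLT 2022. arXiv:2102.08352.
\bibitem[AW02]{AW02} R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inf. Theory} 48, 2002.
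\bibitem[BDGV26]{BDGV26} F. Brand\~ao, A. Dalzell, A. Gily\'en and F. Vasconcelos. Solving sparse SDPs in sublinear time: a classical algorithm inspired by the quantum OR lemma. arXiv:2609.40302, 2026.
\bibitem[Bha97]{Bha97} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem[BLSS20]{BLSS20} J. van den Brand, Y. T. Lee, A. Sidford and Z. Song. Solving tall dense linear programs in nearly linear time. STOC 2020.
\bibitem[CJST19]{CJST19} Y. Carmon, Y. Jin, A. Sidford and K. Tian. Variance reduction for matrix games. NeurIPS 2019.
\bibitem[CLM+15]{CLM15} M. B. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.
\bibitem[CLS19]{CLS19} M. B. Cohen, Y. T. Lee and Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
\bibitem[GHS20]{GHS20} U. Ghai, E. Hazan and Y. Singer. Exponentiated gradient meets gradient descent. ALT 2020.
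\bibitem[Gro11]{Gro11} D. Gross. Recovering low-rank matrices from few coefficients in any basis. \emph{IEEE Trans. Inf. Theory} 57, 2011.
\bibitem[HJSTZ22]{HJSTZ22} B. Huang, S. Jiang, Z. Song, R. Tao and R. Zhang. Solving SDP faster: a robust IPM framework and efficient implementation. FOCS 2022. arXiv:2101.08208.
\bibitem[HMT11]{HMT11} N. Halko, P.-G. Martinsson and J. A. Tropp. Finding structure with randomness. \emph{SIAM Review} 53, 2011.
\bibitem[JKLPS20]{JKLPS20} H. Jiang, T. Kathuria, Y. T. Lee, S. Padmanabhan and Z. Song. A faster interior point method for semidefinite programming. FOCS 2020. arXiv:2009.10217.
\bibitem[JLSW20]{JLSW20} H. Jiang, Y. T. Lee, Z. Song and S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. STOC 2020.
\bibitem[KLM+14]{KLM14} M. Kapralov, Y. T. Lee, C. Musco, C. Musco and A. Sidford. Single pass spectral sparsification in dynamic streams. FOCS 2014.
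\bibitem[LR83]{LR83} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.} 23, 1983.
\bibitem[LSW15]{LSW15} Y. T. Lee, A. Sidford and S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS 2015.
\bibitem[LV21]{LV21} Y. T. Lee and S. Vempala. Tutorial on the robust interior point method. arXiv:2108.04734, 2021.
\bibitem[Ope26]{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
\bibitem[Per20]{Per20} F. Permenter. A geodesic interior-point method for linear optimization over symmetric cones. arXiv:2008.08047, 2020.
\bibitem[SS11]{SS11} D. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40, 2011.
\bibitem[SZ26]{SZ26} Z. Song and R. Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757, 2026.
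\bibitem[Tro12]{Tro12} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem[Uzn26]{Uzn26} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.
\bibitem[ZXG18]{ZXG18} D. Zhou, P. Xu and Q. Gu. Stochastic nested variance reduction for nonconvex optimization. NeurIPS 2018.
\end{thebibliography}

\end{document}
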